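\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\d{{\rm d}}\def\pd{\partial}\def\ep{\epsilon}\def\vt{\vartheta}
\def\le{\leqslant}\def\ge{\geqslant}\def\sm{\setminus}
\def\Re{\mathop{\rm Re}}\def\Im{\mathop{\rm Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}
\title{Uniqueness of Lagrangian mean curvature flows and special Lagrangians asymptotic to two planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
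\begin{document}
\maketitle

\begin{abstract}
We strengthen the uniqueness theorems of Imagi, Joyce and Oliveira dos Santos in three ways.
\smallskip

\noindent{\bf(a)} We classify the oriented Lagrangian mean curvature flows coming out of the asymptotic planes of a Joyce--Lee--Tsui expander, or of its product with $\R^k$. The planes may have any multiplicities. The flow need not be self-similar, exact, Maslov zero or embedded, and it may have singularities. It is always a sum of planes and Joyce--Lee--Tsui solutions.
\smallskip

\noindent{\bf(b)} Joyce--Lee--Tsui expanders are unique among all Lagrangian integral cycles solving the expander equation, apart from the pair of planes.
\smallskip

\noindent{\bf(c)} A special Lagrangian with any number of ends, which approaches the two asymptotic planes of a Lawlor neck, is a sum of Lawlor necks and planes.
\smallskip

The proofs use an explicit subsolution, quadratic in the position, in place of Floer theory.
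\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves three theorems about flows and submanifolds whose asymptotic cone is made of two Lagrangian planes. Their full statements are Theorems \ref{flow}--\ref{SL}, and the definitions are in \S\ref{s2}.

For $\phi=(\phi_1,\ldots,\phi_m)\in(0,\pi)^m$ put $|\phi|=\phi_1+\cdots+\phi_m$ and
\[
\Pi_0=\R^m,\qquad \Pi_\phi=\diag(e^{i\phi_1},\ldots,e^{i\phi_m})\,\R^m .
\]
When $|\phi|\le\pi$ an explicit Lagrangian $L_\phi\subset\C^m$ is asymptotic to $\Pi_0\cup\Pi_\phi$. It is a Lawlor neck \cite{Law} if $|\phi|=\pi$, and a Joyce--Lee--Tsui expander \cite{JLT} for Lagrangian mean curvature flow (LMCF) if $|\phi|<\pi$. We then orient the planes as the ends of $L_\phi$, and write $\hat\Pi=\Pi\times\R^k\subset\C^{m+k}$.

\begin{thm}\label{A}
Let $m\ge2$, $k\ge0$ and $|\phi|<\pi$. Suppose $M_t$, $t>0$, is an oriented, properly immersed LMCF in $\C^{m+k}$ with bounded area ratios, which converges as $t\to0$ to $N_0\hat\Pi_0+N_\phi\hat\Pi_\phi$ for some integers $N_0,N_\phi\ge0$. Then $M_t$ is a sum of copies of $\hat\Pi_0$, $\hat\Pi_\phi$ and $\sqrt{2t}\,L_\phi\times\R^k$.

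If we allow a singular set of zero $(m+k)$-dimensional parabolic Hausdorff measure, the only new feature is that each copy of $\hat\Pi_0+\hat\Pi_\phi$ may stay at rest for a time before it starts to expand.
\end{thm}

\begin{thm}\label{B}
{\bf(a)} Let $m\ge2$, $k\ge0$ and $|\phi|<\pi$. A Lagrangian integral cycle in $\C^{m+k}$ which satisfies the expander equation weakly, and has tangent cone $\hat\Pi_0+\hat\Pi_\phi$ at infinity, is this cone or $L_\phi\times\R^k$.

{\bf(b)} For $m\ge3$ and every $\phi\in(0,\pi)^m$, a closed, embedded, orientable, Asymptotically Conical LMCF expander with cone $\Pi_0\cup\Pi_\phi$ is exact. So \cite[Th.~1.2]{IJO} holds with `orientable' in place of `exact'.
\end{thm}

\begin{thm}\label{C}
Let $m\ge3$ and $|\phi|=\pi$. A special Lagrangian integral cycle in $\C^m$ whose distance from $\Pi_0\cup\Pi_\phi$ tends to zero at infinity is a finite sum of dilates of $L_\phi$ and copies of $\Pi_0,\Pi_\phi$. The same holds if the cycle is only assumed stationary, provided its tangent cone at infinity is $N_0\Pi_0+N_\phi\Pi_\phi$ as a current and as a varifold.
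\end{thm}

\begin{rem}
Imagi, Joyce and Oliveira dos Santos \cite{IJO} used Fukaya categories to prove that, for $m\ge3$, the Lawlor necks and Joyce--Lee--Tsui expanders are unique among smooth exact Lagrangians asymptotic to two transverse planes of multiplicity one.

For expanders, Lotay and Neves \cite{LoNe} had treated the smooth Maslov zero case with $m=2$. Recently H.~Yuan \cite[Th.~3.2]{YuH} showed that the forward blow-down of an exact, embedded, almost calibrated translator with cone $\hat\Pi_0\cup\hat\Pi_\phi$, $k=1$, is $\sqrt{2t}\,L_\phi\times\R$, assuming $|H|$ uniformly continuous when $m\ge3$. We know of no earlier uniqueness theorem in this setting for expanders with nonzero Maslov class, for general singular expanders, or for cones of higher multiplicity.

For special Lagrangians, Y.~Li and Sz\'ekelyhidi \cite[Th.~48]{LiSz} allowed singular limits of smooth exact Lagrangians. After work of Lee \cite{Lee}, X.~Li and Wang \cite{LiWa} classified all stationary integral cycles with tangent cone $\Pi_0+\Pi_\phi$ at infinity, for $|\phi|=\pi$. Chang, Qiu and Zhang \cite[Th.~1.2]{CQZ} dealt with special Lagrangian cycles when $|\phi|=2\pi,\ldots,(m-2)\pi$. These results are all for multiplicity one. For $m\ge3$, a cycle as in \cite{LiWa} satisfies the distance hypothesis of Theorem \ref{C} after a translation \cite[\S2.2]{LiWa}, so Theorem \ref{C} extends their theorem to arbitrary multiplicities.
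\end{rem}

\begin{rem}
Theorems \ref{A}, \ref{B}(a) and \ref{C} concern the oriented pairs of planes for which a neck exists. The case $|\phi|\ge(m-1)\pi$ is the same with the planes exchanged. For other pairs we prove only Theorem \ref{B}(b), whose last sentence relies on \cite{IJO}. We do not treat nonorientable expanders, or special Lagrangians asymptotic to nontransverse planes.
\end{rem}

Here is the method. The neck $L_\phi$ is a union of ellipsoids lying in a path of Lagrangian planes $\Pi_{\psi(\tau)}$, $0<\tau<T$, which runs from $\Pi_0$ to $\Pi_\phi$. We introduce a weighted squared distance to these planes,
\begin{equation}\label{D}
D(z,\tau)=\sum_{j=1}^m\bigl(\cot\psi_j(\tau)+\cot(\phi_j-\psi_j(\tau))\bigr)\bigl(\Im(e^{-i\psi_j(\tau)}z_j)\bigr)^2 ,
\end{equation}
and prove two facts.
\begin{itemize}
\item[(i)] If $|\phi|<\pi$, then $D(z,-\theta)$ is a subsolution of the heat equation along \emph{every} LMCF whose phase $\theta$ lies in $(-T,0)$.
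\item[(ii)] If $|\phi|=\pi$, then $\min_\tau D(z,\tau)$ is subharmonic on \emph{every} special Lagrangian, away from $\Pi_0\cup\Pi_\phi$.
\end{itemize}
Since $D$ vanishes on all dilates of $L_\phi$ at once, we never have to match an invariant of the unknown Lagrangian with that of a model, as is done in \cite{IJO,LiWa}. This is why multiplicities and waiting times cause no difficulty. The proof of Theorem \ref{A} has four steps.
\begin{itemize}
\item[(A)] Show that $e^{i\theta}$ stays in the short arc between the phases of the two planes. This forces the Maslov class to vanish.
\item[(B)] Use (i) to show that $D$ vanishes on the flow.
\item[(C)] Deduce that each piece of the flow is a plane or an expanding neck.
\item[(D)] Count the pieces.
\end{itemize}

The linear algebra behind (i) and (ii) is the trace inequality of Li and Wang \cite[\S3]{LiWa}, which is related to Y.~Yuan's convexity theorem \cite{YuY}. What we add is the function $D$, with the phase as an extra variable. Integrating functions of the phase along the flow, as in (A), goes back to Neves \cite{Nev}; see also the calibration energy of Miura and Rupp \cite{MiRu}.

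Section \ref{s2} describes the necks and our class of flows. Section \ref{s3} proves (i) and (ii), and \S\ref{s4} states and proves the main results. Appendix \ref{sA} contains two maximum principles.

\section{Special Lagrangians and LMCF expanders}\label{s2}

\subsection{Notation}

We write $z=x+iy\in\C^m$ and $\Omega=\d z_1\wedge\cdots\wedge\d z_m$. The \emph{phase} $\theta$ of an oriented Lagrangian plane $\xi$ is given by $\Omega|_\xi=e^{i\theta}{\rm vol}_\xi$. Without an orientation it is defined modulo $\pi$. We call $\xi$ \emph{special} if $\theta\in\pi\Z$. By simultaneous diagonalization, each Lagrangian plane has an orthonormal basis
\begin{equation}\label{normal}
e^{i\vt_1}o_1,\ldots,e^{i\vt_m}o_m,\qquad \vt_1+\cdots+\vt_m\equiv\theta\mod\pi,
\end{equation}
with $o_1,\ldots,o_m$ an orthonormal basis of $\R^m$. We write $\tr_\xi\nabla^2f$ for the trace over $\xi$ of the ambient Hessian of $f$, and $v^\top,v^\perp$ for tangential and normal parts.

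A Lagrangian has mean curvature $H=J\nabla\theta$. Along an LMCF, with $\pd_t$ the derivative along normal trajectories, the coordinate functions and the local branches of $\theta$ satisfy $(\pd_t-\Delta)u=0$. An \emph{expander} is a Lagrangian $L$ with $H=z^\perp$, so that $\sqrt{2t}\,L$ is an LMCF. The equation $H=\alpha z^\perp$ with $\alpha>0$ reduces to this by scaling.

\subsection{Lawlor necks and Joyce--Lee--Tsui expanders}

\begin{ex}\label{neck}
Let $m\ge2$ and $|\phi|<\pi$, and put $\alpha=1$; or let $m\ge3$ and $|\phi|=\pi$, and put $\alpha=0$. For $a_1,\ldots,a_m>0$ and $s\in\R$ define
\begin{gather*}
P(s)=s^{-2}\Bigl(e^{\alpha s^2}\prod_j(1+a_js^2)-1\Bigr),\qquad r_j(s)=(a_j^{-1}+s^2)^{1/2},\\
\tau(s)=\int_{-\infty}^sP^{-1/2},\qquad \psi_j(s)=\int_{-\infty}^sr_j^{-2}P^{-1/2}.
\end{gather*}
By \cite[Th.s C and D]{JLT} we can fix the $a_j$ so that $\psi_j(+\infty)=\phi_j$ for all $j$. From now on we use $\tau\in(0,T)$ as the parameter, where $T=\tau(+\infty)<\infty$, and a prime means $\d/\d\tau$. Put $Z(\tau)=\diag(r_je^{i\psi_j})$. By the same theorems,
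\[
L_\phi=\{Z(\tau)u:\tau\in(0,T),\ u\in\R^m,\ |u|=1\}
\]
is a closed, embedded Lagrangian diffeomorphic to $S^{m-1}\times\R$, asymptotic to $\Pi_0\cup\Pi_\phi$, with $H=\alpha z^\perp$.

Define $\gamma\in(0,\pi)$ by $\cot\gamma=-s\sqrt P$. Then $(s^2)'=-2\cot\gamma$, so
\begin{equation}\label{ode}
\psi_j'=r_j^{-2},\qquad r_j'=-r_j^{-1}\cot\gamma,\qquad \psi_j''=2(\psi_j')^2\cot\gamma .
\end{equation}
The logarithmic derivative of $\sin^{-2}\gamma=e^{\alpha s^2}\prod_j(a_jr_j^2)$ gives $\gamma'=\alpha+\sum_j\psi_j'$. As $\gamma\to0$ when $\tau\to0$, and $\gamma\to\pi$ when $\tau\to T$, we get
\begin{equation}\label{gamma}
\gamma=\psi_1+\cdots+\psi_m+\alpha\tau,\qquad \alpha T=\pi-|\phi|.
\end{equation}
The $\psi_j$ extend continuously to $[0,T]$, and $\psi_j(T-\tau)=\phi_j-\psi_j(\tau)$ because $P$ and $r_j$ are even in $s$.

The proof of the next lemma shows that $L_\phi$ has phase $-\alpha\tau$ modulo $\pi$. We orient $L_\phi$, $\Pi_0$ and $\Pi_\phi$ so that their phases are $-\alpha\tau$, $0$ and $-\alpha T$.
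\end{ex}

The planes $\Pi_{\psi(\tau)}$, $\tau\in[0,T]$, are pairwise transverse. Put
\[
\Sigma=\{Z(\tau)u:\tau\in(0,T),\ u\in\R^m\sm\{0\}\}=\bigcup_{0<\tau<T}\Pi_{\psi(\tau)}\sm\{0\}.
\]

\begin{lem}\label{cone}
The set $\Sigma$ is a closed $(m+1)$-dimensional submanifold of $\C^m\sm(\Pi_0\cup\Pi_\phi)$, on which $\tau$ and $R=|u|$ are smooth functions. The level sets of $R$ are the dilates $RL_\phi$. At each $z\in\Sigma$, the only Lagrangian plane in $T_z\Sigma$ with phase $-\alpha\tau$ modulo $\pi$ is $T_z(RL_\phi)$.
\end{lem}

\begin{proof}
By \eqref{ode}, the map $(\tau,u)\mapsto Z(\tau)u$ has derivative
\[
(\dot\tau,\dot u)\longmapsto\bigl(e^{i\psi_j}[\,r_j\dot u_j+\dot\tau(i-\cot\gamma)\nu_j]\bigr)_{j=1}^m,\qquad \nu_j=u_j/r_j .
\]
This is injective, and the first two claims follow. After applying $\diag(e^{-i\psi_j})$, the space $T_z\Sigma$ becomes $\nu^\perp\oplus\C\nu$, where $\nu^\perp\subset\R^m$. The symplectic form on this space has kernel $\nu^\perp$, so its Lagrangian planes are the $\nu^\perp\oplus e^{i\vt}\R\nu$ for $\vt\in\R/\pi\Z$. The corresponding plane in $T_z\Sigma$ has phase $\sum_j\psi_j+\vt$, so there is exactly one with each phase. The plane $T_z(RL_\phi)$, given by $\dot u\perp u$, has $\vt=-\gamma$. Its phase is $-\alpha\tau$ by \eqref{gamma}.
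\end{proof}

\subsection{Flows with singularities}

\begin{dfn}\label{adm}
An \emph{admissible flow} in $\C^n$ on $(0,t_*)$, where $t_*\le\infty$, consists of a closed set $S\subset\C^n\times(0,t_*)$, an $(n+1)$-manifold $M$ without boundary, and a proper immersion $(p,t):M\to(\C^n\times(0,t_*))\sm S$, such that:
\begin{itemize}
\item[(a)] $t$ is a submersion, and its level sets $M_t$ are Lagrangian, are oriented continuously in $t$, and move by mean curvature;
\item[(b)] the area measures $\mu_t$ of $M_t$, counted with multiplicity, satisfy $\mu_t(B_r)\le\Lambda r^n$ for some $\Lambda$, all $t$ and all balls $B_r$;
\item[(c)] $S$ has zero $n$-dimensional parabolic Hausdorff measure. That is, each compact subset of $S$ can be covered by sets $B_{r_l}(p_l)\times(t_l-r_l^2,t_l+r_l^2)$ with $\sum_lr_l^n$ arbitrarily small.
\end{itemize}
The flow is \emph{smooth} if $S=\emptyset$. It \emph{starts from} a sum $\mathcal C$ of oriented Lagrangian planes if $\int f(p,e^{i\theta})\,\d\mu_t\to\int_{\mathcal C}f(p,e^{i\theta})$ as $t\to0$ for all $f\in C_c(\C^n\times{\rm U}(1))$.
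\end{dfn}

Only $e^{i\theta}$ is assumed to be globally defined. The next lemma is proved in \S\ref{sA1}. Put $\zeta(p)=\exp(-\sqrt{1+|p|^2})$.

\begin{lem}\label{int}
Consider an admissible flow starting from $\mathcal C$.

{\bf(a)} Let $f\ge0$ be continuous on $\C^n\times{\rm U}(1)$ with $f=O(1+|p|^2)$. Suppose that $u=f(p,e^{i\theta})$ is smooth on $M$ and $(\pd_t-\Delta)u\le\kappa|H|^2u+c$, for constants $\kappa\in[0,1)$ and $c\ge0$. Then, with $C_0$ depending only on $n,\kappa,\Lambda$,
\[
\int u\zeta\,\d\mu_t\le e^{C_0t}\Bigl(\int_{\mathcal C}f\zeta+C_0ct\Bigr).
\]

{\bf(b)} For $f\in C_c^\infty(\C^n)$ we have $\int f\,\d\mu_t-\int_{\mathcal C}f=\int_0^t\!\int(H\cdot\nabla f-|H|^2f)\,\d\mu_s\,\d s$.
\end{lem}

\section{The subsolution}\label{s3}

\subsection{The trace inequality}

For $\vt\in\R$ and $\beta\in(0,\pi)$ put
\[
g(\vt,\beta)=\sin^2\vt\cot\beta-\sin\vt\cos\vt=\frac{\sin\vt\,\sin(\vt-\beta)}{\sin\beta}.
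\]
The following lemma and its proof are due to Li and Wang \cite[\S3.1]{LiWa}. We include the argument because we need the lower bound for every phase.

\begin{lem}\label{trace}
Let $m\ge2$, and let $B$ be a real symmetric $m\times m$ matrix with eigenvalues $\cot\beta_j$, where $\beta_j\in(0,\pi)$ and $\beta=\sum_j\beta_j\le\pi$. Let $\xi$ be a Lagrangian plane with phase $\vt$ modulo $\pi$ and orthonormal basis $x^l+iy^l$, $l=1,\ldots,m$. Then
\[
\sum_l(y^l\cdot By^l-x^l\cdot y^l)\ge\begin{cases}g(\vt,\beta)&\text{if }\beta<\pi,\\ 0&\text{if }\beta=\pi\text{ and }\vt\in\pi\Z.\end{cases}
\]
\end{lem}

\begin{proof}
In the basis \eqref{normal} the left side is $\sum_l\bigl((o_l\cdot Bo_l)\sin^2\vt_l-\sin\vt_l\cos\vt_l\bigr)$. By Birkhoff's theorem on doubly stochastic matrices, $(o_l\cdot Bo_l)_l$ is a convex combination of permutations of $(\cot\beta_l)_l$. So it is enough to bound $\sum_lg(\vt_l,\beta_l)$ for each ordering of the $\beta_l$. If $\beta_1+\beta_2<\pi$, expanding the square shows that
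\begin{align*}
&g(\vt_1,\beta_1)+g(\vt_2,\beta_2)-g(\vt_1+\vt_2,\beta_1+\beta_2)\\
&\qquad=\frac{\bigl|e^{i(\beta_1+\beta_2)}\sin\vt_1\sin\beta_2-e^{i(\vt_1+\vt_2)}\sin\vt_2\sin\beta_1\bigr|^2}{\sin\beta_1\sin\beta_2\sin(\beta_1+\beta_2)}\ge0 .
\end{align*}
As $g$ has period $\pi$ in $\vt$, the case $\beta<\pi$ follows by induction. In the second case the first $m-1$ terms sum to at least $g(-\vt_m,\pi-\beta_m)=-g(\vt_m,\beta_m)$.
\end{proof}

\subsection{The main inequality}

Work in the situation of Example \ref{neck}. For a function $F(z,\tau)$, a Lagrangian plane $\xi$ and a vector $v\in\xi$, define
\[
Q_{\xi,v}[F]=\tr_\xi\nabla^2F+2v\cdot\nabla F_\tau+F_{\tau\tau}|v|^2,
\]
where $\nabla$ acts on $z$. If $\tau$ is a solution of the heat equation along an LMCF in $\C^m$, the chain rule gives
\begin{equation}\label{chain}
(\pd_t-\Delta)\bigl(F(z,\tau)\bigr)=-Q_{\xi,v}[F],\qquad \xi=T_zM_t,\quad v=\nabla\tau .
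\end{equation}

Let $\sigma(z)=(e^{i\phi_j}\bar z_j)_j$. This isometry exchanges $\Pi_0$ and $\Pi_\phi$, and takes a Lagrangian plane of phase $\vt$ to one of phase $|\phi|-\vt$ modulo $\pi$. Write $\tilde y=\Im\sigma(z)$, so that $|y|$ and $|\tilde y|$ are the distances from $z$ to $\Pi_0$ and $\Pi_\phi$.

\begin{prop}\label{key}
The function $D$ in \eqref{D} has $D_{\tau\tau}>0$ for $z\ne0$. For all $z\in\C^m$, $\tau\in(0,T)$, Lagrangian planes $\xi$ and $v\in\xi$, the following hold.

{\bf(a)} If $\alpha=0$ and $\xi$ is special, then $Q_{\xi,v}[D]\ge0$.

{\bf(b)} If $\alpha=1$ and $\xi$ has phase $-h$ modulo $\pi$, then
\[
Q_{\xi,v}[D]\ge2e(h,\tau)+2e(T-h,T-\tau),\qquad e(h,\tau)=\frac{\sin h\,\sin(\tau-h)}{\sin\tau}.
\]
In particular, $Q_{\xi,v}[D]\ge0$ when $h=\tau$.
\end{prop}

\begin{proof}
Put $K(\tau)=\diag(\cot\psi_j)$ and $F(z,\tau)=y\cdot Ky-x\cdot y$. With $Y_j=\Im(e^{-i\psi_j}z_j)$ we have
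\begin{gather}
F(z,\tau)=\sum_j\frac{y_jY_j}{\sin\psi_j},\qquad F(\sigma z,T-\tau)=-\sum_j\frac{\tilde y_jY_j}{\sin(\phi_j-\psi_j)},\nonumber\\
y_j\sin(\phi_j-\psi_j)-\tilde y_j\sin\psi_j=Y_j\sin\phi_j.\label{Y}
\end{gather}
Since $\cot\psi_j+\cot(\phi_j-\psi_j)=\sin\phi_j/(\sin\psi_j\sin(\phi_j-\psi_j))$, these give
\begin{equation}\label{split}
D(z,\tau)=F(z,\tau)+F(\sigma z,T-\tau).
\end{equation}

We now estimate $Q_{\xi,v}[F]$. By \eqref{ode},
\[
(\cot\psi_j)'=-\frac{\psi_j'}{\sin^2\psi_j},\qquad(\cot\psi_j)''=\frac{2(\psi_j')^2}{\sin^2\psi_j}(\cot\psi_j-\cot\gamma).
\]
The second expression is positive, as $0<\psi_j<\gamma<\pi$ by \eqref{gamma}. With \eqref{split} this proves $D_{\tau\tau}>0$ for $z\ne0$. By continuity we may assume $y\ne0$. Put $\eta=K'y\ne0$. Then
\[
F_{\tau\tau}=2W,\qquad\text{where}\quad W=\sum_j\eta_j^2\sin^2\psi_j\,(\cot\psi_j-\cot\gamma)>0 .
\]
Let $x^l+iy^l$ be an orthonormal basis of $\xi$, in which $v$ has components $v_l$. Completing the square in each $v_l$ gives
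\begin{equation}\label{square}
\begin{split}
\tfrac12Q_{\xi,v}[F]&=\sum_l\bigl(y^l\cdot Ky^l-x^l\cdot y^l+2v_l\,\eta\cdot y^l+Wv_l^2\bigr)\\
&\ge\sum_l(y^l\cdot By^l-x^l\cdot y^l),\qquad B=K-W^{-1}\eta\eta^{\sf T}.
\end{split}
\end{equation}

To apply Lemma \ref{trace} we need the angle sum of $B$. For $\lambda\in[0,1]$ let $B_\lambda=K-\lambda W^{-1}\eta\eta^{\sf T}$, with eigenvalues $\cot\beta_j(\lambda)$, $\beta_j(\lambda)\in(0,\pi)$. Then $\sum_j\beta_j(\lambda)$ is a continuous argument of $\det(B_\lambda+iI)$, equal to $\sum_j\psi_j$ at $\lambda=0$. Using $(\cot\psi+i)^{-1}=\sin^2\psi\,(\cot\psi-i)$, we find
\[
\frac{\det(B_\lambda+iI)}{\det(K+iI)}=1-\frac\lambda W\sum_j\eta_j^2\sin^2\psi_j\,(\cot\psi_j-i).
\]
This has positive imaginary part for $\lambda>0$. At $\lambda=1$ it is a positive multiple of $i-\cot\gamma$, which has argument $\pi-\gamma$. Therefore, by \eqref{gamma},
\[
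\sum_j\beta_j(1)=\sum_j\psi_j+\pi-\gamma=\pi-\alpha\tau ,
\]
whatever the value of $y$. So \eqref{square} and Lemma \ref{trace} give $Q_{\xi,v}[F]\ge0$ in case (a), and $Q_{\xi,v}[F]\ge2g(-h,\pi-\tau)=2e(h,\tau)$ in case (b).

The second term of \eqref{split} contributes $Q_{\sigma\xi,-\sigma v}[F]$, evaluated at $(\sigma z,T-\tau)$. The plane $\sigma\xi$ is special in case (a), and has phase $|\phi|+h\equiv-(T-h)$ in case (b). The proposition follows.
\end{proof}

\subsection{Parabolic and elliptic forms}

The coefficients of $D$ blow up at $\tau=0,T$, which is where our flows start. We avoid this by compressing the interval.

\begin{cor}\label{par}
Let $\alpha=1$. For $0<\ep<T/2$ and $h\in[0,T]$ put $\tau_\ep(h)=\ep+(1-2\ep/T)h$. There is $C$, depending only on $T$, such that $Q_{\xi,v}[D]\ge-C\ep$ at $(z,\tau_\ep(h))$ whenever $\xi$ has phase $-h$ modulo $\pi$. Also, as $\ep\to0$,
\[
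D(z,\tau_\ep(0))=o(1)|z|^2\ \text{ on }\Pi_0,\qquad D(z,\tau_\ep(T))=o(1)|z|^2\ \text{ on }\Pi_\phi .
\]
\end{cor}

\begin{proof}
We have $\tau_\ep(h)-h=\ep(1-2h/T)$. If $h\le T/2$ then $e(h,\tau_\ep(h))\ge0$. If $h>T/2$ then $\tau_\ep(h)\in[T/2,T]\subset(0,\pi)$, so $|e(h,\tau_\ep(h))|\le C\ep$. As $T-\tau_\ep(h)=\tau_\ep(T-h)$, the first claim follows from Proposition \ref{key}(b). On $\Pi_0$,
\[
D(x,\ep)=\sum_j\frac{\sin\phi_j\sin\psi_j(\ep)}{\sin(\phi_j-\psi_j(\ep))}\,x_j^2=o(1)|x|^2,
\]
and the claim for $\Pi_\phi$ follows from $D(\sigma z,T-\tau)=D(z,\tau)$.
\end{proof}

In the special Lagrangian case we can eliminate $\tau$, in the manner of Kiselman's minimum principle \cite{Kis}.

\begin{cor}\label{ell}
Let $\alpha=0$. The function $D_*(z)=\min_\tau D(z,\tau)$ is well defined and smooth on $\C^m\sm(\Pi_0\cup\Pi_\phi)$, and its zero set is $\Sigma$. It satisfies $0\le D_*\le C|y||\tilde y|$, and $\tr_\xi\nabla^2D_*\ge0$ for every special Lagrangian plane $\xi$.
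\end{cor}

\begin{proof}
Put $\ell_j=\sin\psi_j/\sin(\phi_j-\psi_j)$, which runs from $0$ to $\infty$. By \eqref{Y},
\[
D=\sum_j\bigl(\ell_j^{-1/2}y_j-\ell_j^{1/2}\tilde y_j\bigr)^2/\sin\phi_j .
\]
So if $y,\tilde y\ne0$ then $D\to\infty$ at both ends of $(0,T)$. As $D_{\tau\tau}>0$, the minimum is attained at a unique $\tau$, depending smoothly on $z$. Clearly $D_*(z)=0$ exactly when $z\in\Sigma$. At the minimum,
\[
\tr_\xi\nabla^2D_*=\tr_\xi\nabla^2D-|(\nabla D_\tau)^\top|^2/D_{\tau\tau}=Q_{\xi,v}[D]\ge0,
\]
where $v=-(\nabla D_\tau)^\top/D_{\tau\tau}$. Finally, the ratios $\psi_j'/\psi_1'=r_1^2/r_j^2$ are bounded above and below by positive constants. Hence so are $\psi_j/\psi_1$, $(\phi_j-\psi_j)/(\phi_1-\psi_1)$ and $\ell_j/\ell_1$. Choosing $\tau$ with $\ell_1=|y|/|\tilde y|$ gives $D_*\le C|y||\tilde y|$.
\end{proof}

\section{Uniqueness theorems}\label{s4}

The next four theorems imply Theorems \ref{A}--\ref{C}. In the first two, $m\ge2$, $k\ge0$, $n=m+k$ and $|\phi|<\pi$. We write $p=(z,w)\in\C^m\times\C^k$ and
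\[
E_t=\sqrt{2t}\,L_\phi\times\R^k\quad(t>0),\qquad E_t=\hat\Pi_0+\hat\Pi_\phi\quad(t\le0).
\]

\begin{thm}\label{flow}
Suppose an admissible flow in $\C^n$ on $(0,t_*)$ starts from $N_0\hat\Pi_0+N_\phi\hat\Pi_\phi$, for integers $N_0,N_\phi\ge0$. Then there are an integer $0\le N\le\min(N_0,N_\phi)$ and times $t_1,\ldots,t_N\in[0,t_*)$ such that, for all $t$,
\begin{equation}\label{answer}
M_t=\sum_{i=1}^NE_{t-t_i}+(N_0-N)\hat\Pi_0+(N_\phi-N)\hat\Pi_\phi
\end{equation}
as area measures, and the orientations agree. If the flow is smooth, or is self-expanding about the origin from time $0$, then every $t_i$ is $0$.
\end{thm}

Every flow \eqref{answer} is admissible, with $S=\{0\}\times\R^k\times\{t_i:t_i>0\}$, since $L_\phi$ approaches its cone at a Gaussian rate with all derivatives. So the list is sharp.

\begin{thm}\label{sing}
Let $X$ be a locally integral $n$-cycle in $\C^n$ whose approximate tangent planes are almost all Lagrangian, and whose varifold has generalized mean curvature $H=p^\perp$. Suppose the dilates $\lambda X$ converge to $\hat\Pi_0+\hat\Pi_\phi$ as $\lambda\to0$, as currents and as varifolds. Then $X=\hat\Pi_0+\hat\Pi_\phi$ or $X=L_\phi\times\R^k$.
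\end{thm}

\begin{thm}\label{exact}
Let $m\ge3$ and $\phi\in(0,\pi)^m$. Let $L\subset\C^m$ be a closed, embedded, orientable expander which, outside a compact set, consists of graphs over $\Pi_0$ and $\Pi_\phi$ of maps whose $l$-th derivatives are $O(|z|^{\rho-1-l})$ for all $l\ge0$, where $\rho<2$. Then $L$ is exact and Maslov zero. Consequently, either $|\phi|<\pi$ and $L=L_\phi$, or $|\phi|>(m-1)\pi$ and $L=\diag(e^{i\phi_j})L_{(\pi-\phi_1,\ldots,\pi-\phi_m)}$.
\end{thm}

\begin{thm}\label{SL}
Let $m\ge3$ and $|\phi|=\pi$. Let $V$ be a stationary integral $m$-varifold in $\C^m$ such that $\dist(z,\Pi_0\cup\Pi_\phi)\to0$ as $z\to\infty$ in $\spt V$. Suppose either that
\begin{itemize}
\item[\bf(a)] almost every tangent plane of $V$ is special Lagrangian; or that
\item[\bf(b)] $V$ is the varifold of a locally integral cycle $X$, and $\lambda X\to N_0\Pi_0+N_\phi\Pi_\phi$ as $\lambda\to0$, as currents and as varifolds, for integers $N_0,N_\phi\ge0$.
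\end{itemize}
Then $V$ is a finite sum of dilates $R_iL_\phi$, $R_i>0$, and copies of $\Pi_0$ and $\Pi_\phi$.
\end{thm}

The distance hypothesis cannot be dropped when multiplicities are allowed, since the summands could then be translated independently.

\subsection{Proof of Theorem \ref{flow}}

\noindent{\bf Step (A): the range of the phase.} Recall that $T=\pi-|\phi|<\pi$, and put $b=\pi/(2\pi-T)<1$. Let $G$ be the $2\pi$-periodic function with $G=0$ on $[-T,0]$ and $G(\theta)=\sin b\theta$ on $[0,2\pi-T]$. Then $G\ge0$, and $G''+b^2G\ge0$ as a distribution. Its mollifications $G_\delta$ satisfy the same inequalities, so
\[
(\pd_t-\Delta)G_\delta(\theta)=-G_\delta''(\theta)|H|^2\le b^2|H|^2G_\delta(\theta).
\]
Apply Lemma \ref{int}(a) with $\kappa=b^2$ and $c=0$, and let $\delta\to0$. As $G$ vanishes at the phases $0,-T$ of the two planes, $G(\theta)=0$ on $M$. Thus $e^{i\theta}=e^{-ih}$ for a smooth function $h:M\to[0,T]$, and $(\pd_t-\Delta)h=0$.
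\smallskip

\noindent{\bf Step (B): vanishing of $D$.} The function $|\Im w|^2$ is a subsolution which vanishes on both planes. So $\Im w=0$ on $M$ by Lemma \ref{int}(a). A Lagrangian plane in $\C^m\times\R^k$ contains the symplectic complement $0\times\R^k$ of this subspace. Hence each tangent plane of $M_t$ is $\xi\times\R^k$, where $\xi\subset\C^m$ is Lagrangian with phase $-h$ modulo $\pi$.

Put $u_\ep=D(z,\tau_\ep(h))$, and split the gradient of $\tau_\ep(h)$ as $(v,v')\in\xi\times\R^k$. As in \eqref{chain}, and by Corollary \ref{par},
\[
(\pd_t-\Delta)u_\ep=-Q_{\xi,v}[D]-D_{\tau\tau}|v'|^2\le C\ep .
\]
Lemma \ref{int}(a) and the last part of Corollary \ref{par} show that $\int u_\ep\zeta\,\d\mu_t\to0$ as $\ep\to0$, for each $t$. The $j$-th weight in \eqref{D} is at least $\sin\phi_j$, so Fatou's lemma gives $\Im(e^{-i\psi_j(h)}z_j)=0$ for all $j$. That is,
\begin{equation}\label{inplane}
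z\in\Pi_{\psi(h)}\quad\text{at every point of }M.
\end{equation}

\noindent{\bf Step (C): the pieces of the flow.} On the open set $M^\circ=\{0<h<T\}$, equation \eqref{inplane} gives $z=Z(h)u$ for a smooth map $u:M^\circ\to\R^m$. Put $R=|u|$. Where $u\ne0$ we have $z\in\Sigma$ and $\tau(z)=h$, so $\xi=T_z(RL_\phi)$ by Lemma \ref{cone}. Thus the derivative of $R^2$ along $M_t$ vanishes where $u\ne0$. It also vanishes where $u=0$, so $R$ is locally constant on $M_t\cap M^\circ$. It is never zero, because $z$ has rank $m$ on $M_t$.

So $M_t\cap M^\circ$ is locally an open subset of $RL_\phi\times\R^k$, and has $H=z^\perp/R^2$. The function $R$ on $\Sigma$ is homogeneous of degree one and $\d R$ vanishes on $\xi$, so $\d R(z^\perp)=R$. Hence $\pd_tR=1/R$. On each connected component $M'$ of $M^\circ$ we therefore have $R^2=2(t-t')$ for a constant $t'<t_*$.

Let $\mathcal E=\{(p,t):p\in E_{t-t'},\ \max(0,t')<t<t_*\}$, a connected $(n+1)$-manifold. The map $M'\to\mathcal E\sm S$ is a local diffeomorphism. It is also proper. Indeed, a sequence in $M'$ whose image converges to $(p,t)\in\mathcal E\sm S$ has a subsequence converging in $M$, and at the limit $h=\tau(z)\in(0,T)$, so the limit lies in $M'$. The closed set $S$ has zero $n$-dimensional Euclidean Hausdorff measure, so it does not disconnect $\mathcal E$, and it meets each time slice in a null set. Thus $M'$ is a finite covering of $\mathcal E\sm S$, and for every $t>\max(0,t')$ it contributes to $\mu_t$ a fixed positive integer multiple of $E_{t-t'}$.
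\smallskip

\noindent{\bf Step (D): counting.} We have $t'\ge0$, since otherwise the limit of $\mu_t$ as $t\to0$ would have mass off the two planes. Each $E_{t-t'}$ has density $2$ at infinity, so Definition \ref{adm}(b) bounds the sum of the covering degrees over all components. List the times $t'$, repeated according to degree, as $t_1,\ldots,t_N$.

Let $\hat\mu_t$ be the signed measure on the right of \eqref{answer}. It satisfies the identity in Lemma \ref{int}(b), with the same initial cone as $\mu_t$, because each summand satisfies that identity. On $M\sm M^\circ$ the function $h$ takes an extreme value, so $H=0$ there. The right sides of the identities for $\mu_t$ and $\hat\mu_t$ are therefore equal, and so $\mu_t=\hat\mu_t$. Taking $t>\max_it_i$ and using $\mu_t\ge0$ gives $N\le N_0,N_\phi$. The orientations agree by \eqref{inplane}, since $z\ne0$ determines $h$.

If $t_i>0$ then $|H|$ is unbounded near $(0,t_i)$, which is impossible for a smooth flow. For a self-expanding flow the number of necks does not depend on $t$, so again all $t_i=0$. \qed

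\subsection{Proof of Theorem \ref{sing}}

The mass measures $\mu_t$ of $\sqrt{2t}\,X$ form a Brakke flow, and $\|X\|(B_r(0))\le Cr^n$ for $r\ge1$. So we may let the initial time tend to $0$ in Huisken's monotonicity formula \cite{Hui,Ilm}. The Gaussian area of $\hat\Pi_0+\hat\Pi_\phi$ is at most $2$ at every centre and scale, so the same holds for each $\mu_t$. This gives Definition \ref{adm}(b). Centring the backward heat kernel $\varrho$ at $(p_0,\frac12)$, we also obtain for the density $\Theta$ of $X$
\[
\Theta(p_0)+\int_0^{1/2}\!\!\int\Bigl|\frac{p^\perp}{2t}+\frac{(p-p_0)^\perp}{1-2t}\Bigr|^2\varrho\,\d\mu_t\,\d t\le2 .
\]
If $\Theta(p_0)\ge2$ for some $p_0$, then $p^\perp=\sqrt{2t}\,p_0^\perp$ almost everywhere on $X$, for almost every $t\in(0,\frac12)$. Hence $p^\perp=0$, so the cycle $X$ is a cone, and $X=\hat\Pi_0+\hat\Pi_\phi$.

Suppose instead that $\Theta<2$ everywhere. Every iterated tangent cone of the varifold of $X$ is a stationary integral cone of density less than $2$. It has no boundary modulo $2$, as this property passes to limits of integral varifolds with locally bounded first variation \cite[Th.~1.1]{Wh2}. If such a cone splits off $\R^{n-1}$, its cross-section has an even number of rays, at most three, and so is a line. If it splits off $\R^{n-2}$, the link of its cross-section therefore has density $1$ everywhere. By Allard's theorem \cite{Sim} this link is a union of great circles, and by the density bound it is one circle. So in both cases the cone is a plane of multiplicity one. By Allard's theorem and stratification \cite{Wh1}, $X$ is a smooth, oriented submanifold of multiplicity one outside a closed set $X_{\rm sing}$ of Hausdorff dimension at most $n-3$.

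The set $S=\{(\sqrt{2t}\,p,t):p\in X_{\rm sing},\ t>0\}$ has parabolic dimension at most $n-1$, so $\sqrt{2t}\,X$ is an admissible flow. It starts from $\hat\Pi_0+\hat\Pi_\phi$, by Reshetnyak's continuity theorem, since both the currents and their masses converge. Theorem \ref{flow} now applies. \qed

\subsection{Proof of Theorem \ref{exact}}

Orient $L$. The local branches of $\theta$ satisfy $\Delta\theta+z^\top\cdot\nabla\theta=0$. Each end is simply connected, so on it $\theta$ has a real branch, with a limit $\theta_0$ or $\theta_\phi$ at infinity. We have
\[
(\Delta+z^\top\cdot\nabla)e^{-|z|^2/2}=-(m+|z^\perp|^2)e^{-|z|^2/2}<0,
\]
so by the maximum principle $\theta$ approaches its limits at rate $O(e^{-|z|^2/2})$.

Put $u=\pm\sin(\theta-\theta_0)$, with the sign chosen so that its limit on the second end is nonpositive. Then $u_+=\max(u,0)$ is $O(e^{-|z|^2/2})$. Since $\Delta u+z^\top\cdot\nabla u=-|H|^2u$ and $\Div z^\top=m+|H|^2$, we have $\Div(\nabla u+uz^\top)=mu$. By Kato's inequality, for every $\chi\ge0$ in $C_c^\infty(\C^m)$,
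\[
m\int_Lu_+\chi\le\int_Lu_+(\Delta\chi-z^\top\cdot\nabla\chi).
\]
Take a standard cutoff $\chi$ equal to $1$ on $B_r(0)$ and supported in $B_{2r}(0)$. As $|H|\le|z|$, the bracket is bounded independently of $r$, and it vanishes on $B_r(0)$. Letting $r\to\infty$ gives $u\le0$.

So $e^{i\theta}$ lies in a closed half circle, and $\theta$ has a global real branch. The expander equation says that $\d\theta=\sum_j(y_j\d x_j-x_j\d y_j)$ on $L$, so $L$ is exact. For exact $L$ the last sentence of the theorem is \cite[Th.~4.2]{IJO}. \qed

\subsection{Proof of Theorem \ref{SL}}

\noindent{\bf Step 1: decay.} Choose $r_0$ so that in $\{|z|\ge r_0\}$ the support of $V$ lies within distance $1$ of $\Pi_0\cup\Pi_\phi$, and no point is within distance $2$ of both planes. Let $V_0$ be the part of $V$ in $\{|z|>r_0,\ |y|<2\}$.

Suppose $\kappa>0$ is such that $\tr_\xi\nabla^2|y|^\kappa\ge0$ for $y\ne0$ and almost all tangent planes $\xi$ of $V$. Every $m$-plane has $\tr_\xi\nabla^2|z|^{2-m}\le0$. Apply Lemma \ref{mp} on $\{|z|>r_0,\ 0<|y|<2\}$ to $|y|^\kappa-(|z|/r_0)^{2-m}$, with any $c>0$. This gives
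\begin{equation}\label{decay}
|y|^\kappa\le(|z|/r_0)^{2-m}\quad\text{on }\spt V_0 .
\end{equation}
We can always take $\kappa=1$, by convexity.

In case (a) we can take $\kappa=(m-2)/(m-1)$, the exponent of Stein and Weiss \cite{StWe}. Indeed, in \eqref{normal} we have $\sum_j\vt_j\in\pi\Z$, so $|\sin\vt_l|\le\sum_{j\ne l}|\sin\vt_j|$. By Cauchy--Schwarz, $m\sin^2\vt_l\le(m-1)\sum_j\sin^2\vt_j$. As $2-\kappa=m/(m-1)$,
\[
\tr_\xi\nabla^2|y|^\kappa\ge\kappa|y|^{\kappa-2}\Bigl(\sum_j\sin^2\vt_j-(2-\kappa)\max_l\sin^2\vt_l\Bigr)\ge0 .
\]
Applying $\sigma$ gives the same estimates near $\Pi_\phi$. So on $\spt V$ the distance to $\Pi_0\cup\Pi_\phi$ is $O(|z|^{2-m})$ in both cases, and $O(|z|^{1-m})$ in case (a).
\smallskip

\noindent{\bf Step 2: (b) implies (a).} This adapts an argument of Lee \cite[Th.~3.5]{Lee} to higher multiplicity. Let $\chi=\chi_1(|z|/r)$, where $\chi_1$ is smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By the monotonicity formula,
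\begin{equation}\label{mass}
\int\chi\,\d\|X\|\le(N_0+N_\phi)\int_{\R^m}\chi .
\end{equation}
As $X$ is a cycle, $X(\chi\Re\Omega)=X(\Phi)$, where $\Phi=-\frac1m\,\d\chi\wedge\iota_z\Re\Omega$. The form $\Phi$ is supported in $\{r\le|z|\le2r\}$, has $l$-th derivatives $O(r^{-l})$, and is invariant under $y\mapsto-y$. So on any unit simple $m$-vector it differs from the pullback of $\Phi|_{\Pi_0}$ under $z\mapsto x$ by $O(r^{-2}|y|^2+|\nabla^\top y|^2)$.

By \eqref{decay} and the Caccioppoli inequality for stationary varifolds, the integral of this error over $V_0$ in the annulus is $O(r^{2-m})$. By the constancy theorem and (b), the part of $X$ near $\Pi_0$ projects to $N_0\Pi_0$ outside a ball. Hence it contributes $N_0\int_{\R^m}\chi+O(r^{2-m})$ to $X(\Phi)$. Using $\sigma$, which reverses both the sign of $\Re\Omega$ and the orientations of the planes, the other part contributes $N_\phi\int_{\R^m}\chi+O(r^{2-m})$. With \eqref{mass} this gives
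\[
\int\chi\bigl(1-\Re\Omega(\xi)\bigr)\,\d\|X\|\le Cr^{2-m},
\]
where $\xi$ is the oriented tangent plane. The integrand is nonnegative, so letting $r\to\infty$ shows that $X$ is calibrated by $\Re\Omega$. Thus (a) holds \cite{HaLa}.
\smallskip

\noindent{\bf Step 3: the support.} Put $U=\C^m\sm(\Pi_0\cup\Pi_\phi)$. By Step 1, $|y||\tilde y|=O(|z|^{2-m})$ on $\spt V$. So by Corollary \ref{ell}, the set $\{D_*\ge c\}\cap\spt V$ is a compact subset of $U$ for each $c>0$. Lemma \ref{mp} gives $D_*=0$ on $\spt V\cap U$, that is, $\spt V\cap U\subset\Sigma$.
\smallskip

\noindent{\bf Step 4: decomposition.} Almost every tangent plane of $V$ in $U$ is special and tangent to $\Sigma$, so $\nabla^\top R=0$ by Lemma \ref{cone}. Therefore $f(R)V$ is stationary in $U$ for each smooth $f\ge0$. Taking limits, the restriction $V_I$ of $V$ to $\{z\in\Sigma:R\in I\}$ is stationary in $U$ for each interval $I$, including a single point.

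Let $z_1\in\spt V\cap U$, put $R_1=R(z_1)$, and fix a ball $B\subset U$ centred at $z_1$. For open $I\ni R_1$, the monotonicity formula bounds $\|V_I\|(B)$ below by a positive constant independent of $I$. Shrinking $I$ gives $V_{\{R_1\}}\ne0$. By the constancy theorem, $V_{\{R_1\}}$ is a positive integer multiple of $R_1L_\phi$.

So $\spt V\cap U$ is a union of dilates of $L_\phi$. Their scales are bounded above, by the distance hypothesis. Each of them therefore has a definite amount of area in one fixed ball, and so there are finitely many. Removing them from $V$, with their multiplicities, leaves a stationary integral varifold supported in $\Pi_0\cup\Pi_\phi$. By the constancy theorem it is a sum of copies of the two planes. \qed

\appendix
\section{Additional material}\label{sA}

\subsection{Proof of Lemma \ref{int}}\label{sA1}

Fix $0<t'<t''<t_*$. We first construct smooth functions $\chi_i:\C^n\times[t',t'']\to[0,1]$, with compact support disjoint from $S$, such that $\chi_i\to1$ pointwise off $S$ and
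\begin{equation}\label{cut}
\int_{t'}^{t''}\!\!\int(1+|p|^2)\,\zeta\,\bigl(|\pd_t\chi_i|+|\nabla\chi_i|^2+|\nabla^2\chi_i|\bigr)\,\d\mu_t\,\d t\longrightarrow0 .
\end{equation}
Derivatives of cutoff functions are ambient ones throughout. Cover $S\cap(\bar B_{2i}(0)\times[t',t''])$ by finitely many parabolic balls meeting $S$, with $\sum_lr_l^n<1/i$. Choose $\beta_l$ equal to $1$ on the $l$-th ball and supported in its double, with $|\pd_t\beta_l|+|\nabla\beta_l|^2+|\nabla^2\beta_l|\le Cr_l^{-2}$. Let $b$ be a smooth cutoff with $b(0)=1$ and $b=0$ on $[\frac12,\infty)$. Let $\chi_i$ be $b(\sum_l\beta_l^2)$ times a standard cutoff between $B_i(0)$ and $B_{2i}(0)$. Where $\sum_l\beta_l^2\le1$ we have $|\nabla\sum_l\beta_l^2|^2\le4\sum_l|\nabla\beta_l|^2$. So by Definition \ref{adm}(b) the integral in \eqref{cut} is $O(\sum_lr_l^n+i^{-2})$, as required.

Put $\eta=\chi_i^2\zeta$. Integrating by parts on $M_t$, with tangent plane $\xi$,
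\begin{equation}\label{evol}
\frac{\d}{\d t}\int u\eta\,\d\mu_t=\int\Bigl[\eta(\pd_t-\Delta)u+u\bigl(\pd_t\eta+\tr_\xi\nabla^2\eta+2H\cdot\nabla\eta-|H|^2\eta\bigr)\Bigr]\d\mu_t .
\end{equation}
Now $2H\cdot\nabla\eta-(1-\kappa)|H|^2\eta\le|\nabla\eta|^2/((1-\kappa)\eta)$, and $|\nabla\zeta|+|\nabla^2\zeta|\le C\zeta$. So the right side of \eqref{evol} is at most
\[
C_0\int u\eta\,\d\mu_t+C_0c+C_0\int u\zeta\bigl(|\pd_t\chi_i|+|\nabla\chi_i|^2+|\nabla^2\chi_i|\bigr)\d\mu_t .
\]
Apply Gronwall's inequality, let $i\to\infty$ using \eqref{cut}, and then let $t'\to0$. The area bound controls the tails of all the integrals. This proves (a).

For (b), take $u=1$ in \eqref{evol} and use $2H\cdot\nabla\eta-|H|^2\eta\le-\frac12|H|^2\eta+2|\nabla\eta|^2/\eta$. The same limits give $\int_0^{t''}\!\int|H|^2\zeta\,\d\mu_t\,\d t<\infty$. Now integrate
\[
\frac{\d}{\d t}\int f\chi_i\,\d\mu_t=\int\bigl(f\pd_t\chi_i+H\cdot\nabla(f\chi_i)-|H|^2f\chi_i\bigr)\d\mu_t
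\]
over $[t',t'']$. The terms containing derivatives of $\chi_i$ tend to zero by \eqref{cut} and Cauchy--Schwarz. Letting $t'\to0$ proves (b). \qed

\subsection{A maximum principle for varifolds}

The following lemma is standard.

\begin{lem}\label{mp}
Let $V$ be a stationary integral $m$-varifold in $\C^m$. Let $u$ be smooth on an open set $U$, with $\tr_\xi\nabla^2u\ge0$ for almost all tangent planes $\xi$ of $V$ in $U$. If $\{u\ge c\}\cap\spt V$ is a compact subset of $U$, then $u\le c$ on $\spt V\cap U$.
\end{lem}

\begin{proof}
Choose $r$ so that this compact set lies in $B_r(0)$, and put $u_\ep=u+\ep(|z|^2-r^2)$ on $U\cap B_r(0)$. Let $f$ be smooth and nondecreasing, zero on $(-\infty,c]$ and positive on $(c,\infty)$. The support of the vector field $f(u_\ep)\nabla u_\ep$ meets $\spt V$ in a compact subset of $U\cap B_r(0)$. The first variation formula gives
\[
0=\int\bigl(f'(u_\ep)|\nabla^\top u_\ep|^2+f(u_\ep)\tr_\xi\nabla^2u_\ep\bigr)\d V\ge2m\ep\int f(u_\ep)\,\d V .
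\]
So $u_\ep\le c$ on $\spt V\cap U\cap B_r(0)$. Let $\ep\to0$.
\end{proof}

\end{document}
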